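\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The two-phase problem in infinite dimensions]{The two-phase problem for harmonic measure in infinite dimensions}
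\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{31A15, 28A75, 31C25, 60H07, 60H15}

\begin{abstract}
We prove that if the harmonic measures of two disjoint sets for an Ornstein--Uhlenbeck process, in finite or infinite dimension, are mutually absolutely continuous on a set $E$, then on $E$ they are carried by countably many Lipschitz graphs and are equivalent to surface measure. This extends the solution of Bishop's two-phase conjecture to Wiener space and to the exit laws of stochastic reaction-diffusion equations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two diffusions started on opposite sides of a smooth hypersurface hit it with laws that have the same null sets. The two-phase problem for harmonic measure asks whether this can happen for any reason other than the presence of a hypersurface. Bishop \cite{Bi92} conjectured that in Euclidean space it cannot. This was proved by Azzam, Mourgoglou and Tolsa \cite{AMT} under a capacity density condition, and by the same authors with Volberg \cite{AMTV} in general. Here we show that the answer is the same in infinitely many dimensions, for arbitrary Borel sets. The proof is self-contained apart from classical facts about Gaussian measures, Dirichlet forms and the obstacle problem. It uses no singular integrals, tangent measures or covering lemmas.

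We first describe the setting. Let $I$ be $\{1,\dots,d\}$ or $\mathbb N$, let $\X=\R^I$ with the product topology, and let $H=\ell^2(I)$, with norm $|\cdot|$. Fix arbitrary numbers $\lambda_i>0$, and let $X$ be the diffusion in $\X$ with independent coordinates
\[
dX^i_t=-\lambda_iX^i_t\,dt+\sqrt2\,dB^i_t .
\]
It is symmetric with respect to the Gaussian measure $\gamma=\bigotimes_i N(0,\lambda_i^{-1})$. The choice $\lambda_i=1$ gives the Ornstein--Uhlenbeck process on Wiener space, and $\lambda_i=\pi^2i^2$ gives the stochastic heat equation on an interval. For a Borel set $\Omega\subset\X$ let $\tau=\inf\{t>0:X_t\notin\Omega\}$, and define the \emph{harmonic measure} of $\Omega$ by
\[
\omega_\Omega(B)=\int \Prob_x(0<\tau<\infty,\ X_\tau\in B)\,d\gamma(x).
\]

By a \emph{Lipschitz graph} we mean a compact set $\Gamma\subset\X$, together with a unit vector $e$ having finitely many nonzero coordinates, such that
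\begin{equation}\label{e:graph}
|(x-y)\cdot e|\le\tfrac12|x-y|\quad\text{whenever $x,y\in\Gamma$ and $x-y\in H$.}
\end{equation}
Such a set meets each line parallel to $e$ at most once. Its \emph{surface measure} is $\sigma_\Gamma(B)=\gamma(B+\R e)$, $B\subset\Gamma$. If $\Gamma\subset H$, then $\Gamma$ lies in the graph of a Lipschitz function on $e^\perp$. If $\X=\R^d$, then $\sigma_\Gamma$ has the same null sets as $\mathcal H^{d-1}|_\Gamma$. We call a finite measure \emph{rectifiable} if it is carried by countably many Lipschitz graphs and its restriction to every Lipschitz graph $\Gamma$ is absolutely continuous with respect to $\sigma_\Gamma$.

We can now state the main theorem. The symbol $\wedge$ denotes the minimum of two measures.

\begin{theorem}\label{t:main}
Let $\Omega^+,\Omega^-\subset\X$ be disjoint Borel sets with harmonic measures $\omega^\pm$. Then $\omega^+\wedge\omega^-$ is rectifiable. In particular, if $\omega^+\ll\omega^-\ll\omega^+$ on a Borel set $E$, then $E$ contains disjoint Lipschitz graphs $\Gamma_1,\Gamma_2,\dots$ such that $\omega^\pm(E\setminus\bigcup_j\Gamma_j)=0$ and $\omega^\pm|_{\Gamma_j}$ are mutually absolutely continuous with $\sigma_{\Gamma_j}$.
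\end{theorem}

Since only null sets matter, the theorem passes to nonlinear equations and to fixed starting points. Consider
\begin{equation}\label{e:spde}
\partial_tU=\partial_x^2U+b(U)+\sqrt2\,\dot W\quad\text{on }(0,1),\qquad U(t,0)=U(t,1)=0,
\end{equation}
where $\dot W$ is space-time white noise and $b:\R\to\R$ is locally Lipschitz. For $b(U)=U-U^3$ this is the stochastic Allen--Cahn equation. We identify functions with their sine coefficients, so that $H=L^2(0,1)$.

\begin{corollary}\label{c:spde}
Let $\Omega^\pm$ be disjoint open subsets of $C_0[0,1]$, and let $x^\pm\in\Omega^\pm$. Let $\omega^\pm$ be the law of the exit point from $\Omega^\pm$ of the solution of \eqref{e:spde} started at $x^\pm$, on the event that the exit occurs before any explosion. Then the conclusions of Theorem \ref{t:main} hold with $\lambda_i=\pi^2i^2$. In particular, $\omega^+\perp\omega^-$ outside countably many Lipschitz hypersurfaces of $L^2(0,1)$.
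\end{corollary}

In finite dimensions Theorem \ref{t:main} is known. For open sets it amounts, by Girsanov's theorem, to the following result of \cite{AMT,AMTV}, of which we thus obtain a different proof.

\begin{theorema}
Let $\Omega_1,\Omega_2\subset\R^{n+1}$, $n\ge2$, be disjoint domains whose harmonic measures are mutually absolutely continuous on a Borel set $E\subset\partial\Omega_1\cap\partial\Omega_2$. Then $E$ has an $n$-rectifiable subset of full harmonic measure on which both measures are mutually absolutely continuous with $\mathcal H^n$.
\end{theorema}

The planar case is due to Bishop \cite{Bi91}, following work of Bishop, Carleson, Garnett and Jones \cite{BCGJ}. Under the capacity density condition, \cite{AMT} also characterizes mutual singularity by the absence of tangent points. We do not prove an analogue of that characterization.

The proof of Theorem A in \cite{AMT,AMTV} has three ingredients: the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, the tangent measure analysis of Kenig, Preiss and Toro \cite{KPT}, and a criterion of Girela-Sarri\'on and Tolsa \cite{GT} which comes from the solution of the David--Semmes problem in codimension one \cite{NTV}. Only the first has a form that is independent of the dimension. In infinite dimensions there is no local compactness and no Calder\'on--Zygmund theory with respect to a doubling measure. Moreover, the Lebesgue density theorem \cite{Pr} and the Harnack inequality \cite{BG} can both fail. The existing rectifiability theory in this setting concerns sets which are assumed to have finite perimeter; see \cite{AMP,AF}. We know of no earlier result that derives rectifiability from exit distributions in infinite dimensions.

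Our argument runs as follows. In Section \ref{s:reduction} we move the interface, by solving two obstacle problems, so that the two harmonic measures become comparable \emph{everywhere} while almost all of their common part is kept. A monotonicity formula (Section \ref{s:acf}) then shows that the Green potentials are Lipschitz. It also shows that the divergence of the stress tensor of one of them has the form $\kappa\mu$, where $\mu$ is its harmonic measure and $\kappa$ is a bounded vector field (Section \ref{s:stress}). On a smooth boundary, $\kappa$ is the Poisson kernel times the normal. The main point, which takes the place of the Riesz transform, is that $\kappa\ne0$ almost everywhere (Section \ref{s:kappa}). Otherwise the frequency of the Green potential would be almost monotone, which is incompatible with its vanishing on the other phase. In Section \ref{s:proof} we turn the nonvanishing of $\kappa$ into a function of bounded variation which jumps across the interface, and from it we extract the graphs.

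Several of the tools have a history. The obstacle problem we use is partial balayage \cite{GS}, which Ouyang, Spector and Stockdale \cite{OSS} recently used as a dimension-free substitute for the Calder\'on--Zygmund decomposition. The Gaussian monotonicity formula is Caffarelli's \cite{Ca}, versions with a right-hand side appear in \cite{CJK,EP}, and the Gaussian frequency is Poon's \cite{Po}. The function of bounded variation comes from the functional of Alt and Caffarelli \cite{AC}. Gaussian averages of Green functions at typical boundary points are used by Badger and Jain \cite{BJ} to bound the dimension of harmonic measure in $\R^n$. A Euclidean relative of Section \ref{s:kappa}, proved with Riesz transforms, is the result of Lloret and Tolsa \cite{LT} that density ratios cannot be almost monotone where the density vanishes.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. The mass of a measure $\mu$ is $\|\mu\|$. Integrals with no measure indicated are with respect to $\gamma$.

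\subsection{Gaussian inequalities}

Let $\cC$ be the class of smooth functions of finitely many coordinates that are bounded together with all their derivatives. Let $\cV$ be the class of vector fields obtained by regarding some $\Psi\in C_c^\infty(\R^k;\R^k)$ as a field on $\X$. Put
\[
\divv\Psi=\sum_i(\partial_i\Psi_i-\lambda_ix_i\Psi_i),\qquad L=\divv\nabla .
\]
With $\Lambda=\operatorname{diag}(\lambda_i)$ and $Q_t=\Lambda^{-1}(1-e^{-2t\Lambda})$, the semigroup of $X$ is
\[
P_t\vphi(x)=\Ex\,\vphi\bigl(e^{-t\Lambda}x+Q_t^{1/2}\xi\bigr),
\]
where $\xi$ has independent standard Gaussian coordinates. As operators on $H$,
\begin{equation}\label{e:Q}
\|Q_t\|\le2t,\qquad \|Q_t^{-1/2}e^{-t\Lambda}\|\le(2t)^{-1/2}.
\end{equation}
For $\vphi\in\cC$ and $v\in H$ we have $\nabla P_t\vphi=e^{-t\Lambda}P_t\nabla\vphi$ and
\begin{equation}\label{e:bismut}
v\cdot\nabla P_t\vphi(x)=\Ex\Bigl[\vphi\bigl(e^{-t\Lambda}x+Q_t^{1/2}\xi\bigr)\;\bigl(Q_t^{-1/2}e^{-t\Lambda}v\bigr)\cdot\xi\Bigr].
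\end{equation}
Hence $|\nabla P_t\vphi|\le(2t)^{-1/2}\|\vphi\|_\infty$. If $\vphi>0$, then $P_t\vphi$ is a Gaussian times a Laplace transform, so \eqref{e:Q} gives
\begin{equation}\label{e:harnack}
\nabla^2\log P_t\vphi\ge-\frac1{2t}.
\end{equation}

For fixed $x$ and $t$, let $N(\vphi)=2t\,P_t|\nabla\vphi|^2(x)/P_t\vphi^2(x)$. By \eqref{e:Q}, the following standard facts hold with absolute constants; see \cite{BGL} for (G1), (G3) and (G5).
\begin{itemize}
\item[(G1)] If $p=P_t\one_{\{\vphi\ne0\}}(x)$, then $N(\vphi)\ge1-p$ and $N(\vphi)\ge\frac12\log\frac1p$. These follow from the Poincar\'e and logarithmic Sobolev inequalities.
\item[(G2)] If $\vphi_1\vphi_2=0$ and neither function vanishes identically, then $N(\vphi_1)+N(\vphi_2)\ge2$. This is the Gaussian Friedland--Hayman inequality of Beckner, Kenig and Pipher \cite[Chapter 12]{CS}. We use it only in finite dimensions.
\item[(G3)] (Hypercontractivity.) $P_t(P_{2t}\vphi)^4\le(P_{3t}\vphi^2)^2$.
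\item[(G4)] (Reverse hypercontractivity \cite{Bo}.) For $p>0$ there is $c(p)>0$ such that, if $t\le s\le2t$, $\Prob_x(X_s\in A)\ge p$ and $\Prob_x(X_{s+t}\in B)\ge p$, then $\Prob_x(X_s\in A,\,X_{s+t}\in B)\ge c(p)$.
\item[(G5)] $\Ex|\vphi(\xi)-\Ex\vphi(\xi)|\lesssim\Ex|\nabla\vphi(\xi)|$, and $P_t|\vphi-P_t\vphi(x)|^4(x)\lesssim t^2\|\nabla\vphi\|_\infty^4$.
\end{itemize}
For (G3) and (G4), note that the correlation of $X_s^i$ and $X^i_{s+t}$ under $\Prob_x$ lies between $0$ and $(s/(s+t))^{1/2}$.

\subsection{Potential theory}\label{s:pot}

Let $W$ be the completion of $\cC$ for the inner product $\cE(\vphi,\psi)=\int(\nabla\vphi\cdot\nabla\psi+\vphi\psi)$. Let $\cA=1-L:W\to W^*$ and $G=\cA^{-1}$. Set
\[
K_t=\int_0^te^{-s}P_s\,ds,\qquad\text{so that}\qquad K_t\cA\vphi=\vphi-e^{-t}P_t\vphi .
\]
The process $X$ is properly associated with this quasi-regular Dirichlet form, so the usual potential theory applies \cite{MR,FOT,CF}. We recall what we need.

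Elements of $W$ are taken quasi-continuous, and inequalities between them that hold $\gamma$-a.e.\ hold quasi-everywhere (q.e.). The positive elements of $W^*$ are the measures of finite energy, a class we denote by $\cM$. They are finite, they do not charge exceptional sets, and they act on $W$ by integration. If $0\le\alpha\le\beta\in\cM$, then $\alpha\in\cM$ and $\|\alpha\|_{W^*}\le\|\beta\|_{W^*}$. For $\mu\in\cM$ and $t>0$, $P_t\mu$ is a function in $L^2(\gamma)$ and $\int P_t\vphi\,d\mu=\int\vphi\,P_t\mu$. Thus a $\gamma$-null set is $P_t(x,\cdot)$-null for $\mu$-a.e.\ $x$. Statements with a time parameter hold a.e.\ for each value of the parameter, and we use Fubini's theorem on them without comment.

For a Borel set $\Omega$ and a bounded $f\ge0$, let $G_\Omega f(x)=\Ex_x\int_0^\tau e^{-t}f(X_t)\,dt$. The operator $G_\Omega$ is symmetric. By \cite[Theorem 4.3.1]{FOT}, the map $\vphi\mapsto\Ex_\cdot[e^{-\tau}\vphi(X_\tau)]$ is the $\cE$-orthogonal projection onto the orthogonal complement of the functions that vanish q.e.\ outside $\Omega$. Consequently $u=G_\Omega f$ is in $W$, vanishes q.e.\ outside $\Omega$, and satisfies
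\begin{equation}\label{e:green}
\cA u=f-\mu,\qquad\mu(B)=\int f(x)\,\Ex_x[e^{-\tau};X_\tau\in B]\,d\gamma(x),\qquad\int u\,d\mu=0 .
\end{equation}

The next lemma is a form of Kato's inequality; compare \cite{BP}.

\begin{lemma}\label{l:kato}
Let $w\in W$ and $\cA w=\nu\in\cM-\cM$. Then $\cA w^+=\one_{\{w>0\}}\nu-\ell$, where $\ell\in\cM$ is carried by $\{w=0\}$. In particular, if $w\ge0$, then $\nu\le0$ on $\{w=0\}$.
\end{lemma}

\begin{proof}
For bounded $\vphi\in W$, test the equation with $\vphi\min(w^+/\ve,1)$ and let $\ve\to0$. This gives
\[
\ell(\vphi):=\int_{\{w>0\}}\vphi\,d\nu-\cE(w^+,\vphi)=\lim_{\ve\to0}\frac1\ve\int_{\{0<w<\ve\}}\vphi\,|\nabla w|^2 .
\]
So $\ell$ is a positive element of $W^*$, and $\ell(\min(|w|,1))=0$.
\end{proof}

\begin{lemma}\label{l:balayage}
Given $\alpha,\beta\in\cM$, there are $h\in W$ and a measure $m$ carried by $\{h=0\}$ such that
\[
0\le h\le G\alpha,\qquad0\le m\le\beta,\qquad\cA h=\alpha-\beta+m,\qquad\|\beta-m\|\le\|\alpha\| .
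\]
Moreover, $\beta(\{h>0\})\le\|\alpha\|$, and $K_t\alpha\le K_t\beta$ q.e.\ on $\{h=0\}$ for every $t>0$.
\end{lemma}

\begin{proof}
Let $h$ minimize $\frac12\cE(h,h)-\int h\,d(\alpha-\beta)$ among nonnegative functions. Then $m=\cA h-\alpha+\beta$ is in $\cM$ and $\int h\,dm=0$. Lemma \ref{l:kato} gives $m\le\beta$. Hence $\cA h\le\alpha$, and $h\le G\alpha$. Testing with $1$ gives $\|\alpha\|-\|\beta-m\|=\int h\ge0$. Finally, $\beta=\beta-m$ on $\{h>0\}$, and $K_t(\alpha-\beta)\le K_t\cA h\le h$.
\end{proof}

The last assertion is a version of Hopf's maximal lemma. It will replace the covering theorems.

\section{Reduction to comparable harmonic measures}\label{s:reduction}

\begin{definition}
A \emph{pair of phases with threshold $a>0$} consists of nonnegative $u_1,u_2\in W$ with $u_1u_2=0$ and $\cA u_i=f_i-\mu_i$, where $0\le f_i\le1$, $u_i\ge a$ a.e.\ on $\{f_i>0\}$, and $\mu_i\in\cM$ is carried by $\{u_i=0\}$.
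\end{definition}

For such a pair, $u_i\le Gf_i\le1$, $G\mu_i\le1$ and $\|\mu_i\|\le1$. Also $0=\cE(u_1,u_2)=-\int u_2\,d\mu_1$, and likewise with the indices exchanged. So both measures are carried by $\{u_1=u_2=0\}$.

\begin{lemma}\label{l:balance}
Let $(u_1,u_2)$ be a pair of phases with threshold $a\le1$, and let $c\ge2/a$. There is a pair of phases with threshold $a/2$ whose measures $\mu_1',\mu_2'$ satisfy:
\begin{itemize}
\item[(a)] $\mu_1'\le c\mu_2'$;
\item[(b)] $\mu_1\wedge\mu_2\le\mu_1'\wedge\mu_2'+\rho$ for some measure $\rho$ with $\|\rho\|\le1/c$;
\item[(c)] if $\mu_2\le c\mu_1$, then $\mu_2'\le c\mu_1'$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:balayage} with $\alpha=\mu_1$ and $\beta=c\mu_2$, and let $S=u_1-cu_2+h$. Then $\cA S=f_1-cf_2+m$, and $m$ is carried by $Z=\{u_1=u_2=h=0\}\subset\{S=0\}$. Put $v_1=S^+$ and $v_2=S^-/c$. Since $0\le h\le1$,
\[
v_1\ge u_1,\qquad u_2-1/c\le v_2\le u_2 .
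\]
So $v_i\ge a/2$ on $\{f_i>0\}$. By Lemma \ref{l:kato}, $\cA v_i=f_i-\mu_i'$ with $\mu_i'\in\cM$ carried by $\{S=0\}$. Thus $(v_1,v_2)$ is a pair of phases and $c\mu_2'-\mu_1'=m$, which proves (a).

Lemma \ref{l:kato}, applied to $v_1-u_1$ and to $u_2-v_2$, shows that $\mu_1'\ge\mu_1$ and $\mu_2'\le\mu_2$ on $Z$. Since $\mu_2'\ge m/c$, we get $\mu_1'\wedge\mu_2'\ge\mu_1\wedge(m/c)$. So (b) holds with $\rho=\mu_2-m/c$. For (c), on $Z$ we have $\mu_2'\le\mu_2\le c\mu_1\le c\mu_1'$, and outside $Z$ we have $\mu_2'=\mu_1'/c$.
\end{proof}

The rest of the paper is mostly devoted to the following special case.

\begin{theorem}\label{t:balanced}
If a pair of phases satisfies $\mu_1\le c\mu_2\le c^2\mu_1$ for some $c\ge1$, then $\mu_1$ is rectifiable.
\end{theorem}

\begin{lemma}\label{l:reduce}
Theorem \ref{t:balanced} implies Theorem \ref{t:main}.
\end{lemma}

\begin{proof}
A measure is rectifiable if it is absolutely continuous with respect to a rectifiable one. It is also rectifiable if, for each $\ve>0$, it is at most a rectifiable measure plus a measure of mass $\ve$. Given any pair of phases, apply Lemma \ref{l:balance} twice with the same large $c$, exchanging the indices the second time. The resulting pair satisfies the hypothesis of Theorem \ref{t:balanced}. Letting $c\to\infty$, we see that $\mu_1\wedge\mu_2$ is rectifiable for every pair of phases.

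Now let $\Omega$ be a Borel set and $A_0=\{G_\Omega1>0\}$. By Blumenthal's law, $A_0=\{x:\Prob_x(\tau>0)=1\}$ and $\tau=0$ almost surely from all other points. So the measure $\mu$ in \eqref{e:green} with $f=\one_{A_0}$ has the same null sets as $\omega_\Omega$. To obtain a threshold, fix $a>0$ and put
\[
A_{j+1}=A_j\cap\{G_\Omega\one_{A_j}\ge a\},\qquad A=\bigcap_jA_j .
\]
Then $G_\Omega\one_A\ge a$ on $A$. By the symmetry of $G_\Omega$,
\[
\int_{A_j}G_\Omega\one_{A_j}-\int_{A_{j+1}}G_\Omega\one_{A_{j+1}}\le2\int_{A_j\setminus A_{j+1}}G_\Omega\one_{A_j}\le2a\,\gamma(A_j\setminus A_{j+1}).
\]
Summing over $j$ gives $\int_{A_0\setminus A}G_\Omega\one_{A_0}\le2a$. By symmetry again, $G_\Omega\one_{A_0}=G_\Omega1$ a.e., and this function is positive on $A_0$. Hence $\gamma(A_0\setminus A)\to0$ as $a\to0$, and the measure in \eqref{e:green} with $f=\one_A$ tends to $\mu$ in total variation.

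Applied to $\Omega^+$ and $\Omega^-$, this construction gives pairs of phases $(G_{\Omega^+}\one_{A^+},G_{\Omega^-}\one_{A^-})$. Letting $a\to0$, we conclude that $\omega^+\wedge\omega^-$ is rectifiable. For the last statement of the theorem, note that $\omega^\pm|_E\ll\omega^+\wedge\omega^-$. Make the graphs disjoint, intersect them with $E$, discard the points where $d\omega^+/d\sigma_\Gamma=0$, and exhaust what is left by disjoint compact sets.
\end{proof}

\section{An almost monotonicity formula}\label{s:acf}

In this section the dimension is finite. We need a version of the theorem of Caffarelli, Jerison and Kenig \cite{CJK} with a constant that does not depend on it.

\begin{lemma}\label{l:acf}
There are absolute constants $K,C$ with the following property. Let $\vphi_1,\vphi_2\in W$ be bounded, nonnegative and locally Lipschitz, with $\vphi_1\vphi_2=0$ and $L\vphi_i\ge-b$ for some $b>0$. Fix $x$ and set $M_i(t)=(P_t\vphi_i^2(x))^{1/2}+Kbt$. Then
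\[
\frac{M_1(s)M_2(s)}s\le C\,\frac{M_1(t)M_2(t)}t\qquad\text{for }0<s\le t .
\]
\end{lemma}

\begin{proof}
Let $c_1=e^{-6}$, $K=4/c_1$, $N_*=2-c_1/2$ and $N_i=N(\vphi_i)$. If $N_1\le3$, then (G1) gives $P_t\one_{\{\vphi_1>0\}}(x)\ge c_1$, and then $N_2\ge c_1$. It follows that
\begin{equation}\label{e:gap}
\max(N_1,N_2)\ge N_*\quad\Longrightarrow\quad N_1+N_2\ge2+c_1/2 .
\end{equation}
Let $m_i=(P_t\vphi_i^2(x))^{1/2}$. From $L\vphi_i^2\ge2|\nabla\vphi_i|^2-2b\vphi_i$ we get $2tm_i'\ge N_im_i-2bt$. With $p_i=Kbt/M_i$, this reads
\[
2t\,(\log M_i)'\ge(1-p_i)N_i+p_iN_* .
\]
In particular $M_i$ is increasing; this is also clear if $\vphi_i=0$.

Suppose that $p_1,p_2\le c_1/8$ at time $t$. If $N_1,N_2\le N_*$, the two right-hand sides add up to at least $N_1+N_2\ge2$, by (G2). Otherwise, by \eqref{e:gap}, they add up to at least $(1-c_1/8)(2+c_1/2)\ge2$. So $M_1M_2/t$ is nondecreasing as long as $p_1,p_2\le c_1/8$.

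Given $s\le t$, let $r$ be the first time in $[s,t]$ at which some $p_i\ge c_1/8$. If there is none, we are done. Otherwise, say $i=1$. Then $M_1(r)/r\le8Kb/c_1\le(8/c_1)M_1(t)/t$, and so
\[
\frac{M_1(s)M_2(s)}s\le\frac{M_1(r)M_2(r)}r\le\frac8{c_1}\,\frac{M_1(t)M_2(t)}t .\qedhere
\]
\end{proof}

\section{The stress tensor of the Green potential}\label{s:stress}

From now until the end of Section \ref{s:proof} we fix a pair of phases as in Theorem \ref{t:balanced}, with $\mu_1\ne0$. Implicit constants may depend on $c$ and on the threshold $a$. All times are at most $1$. Put
\[
u=u_1,\quad z=cu_2,\quad w=u-z,\quad\mu=\mu_1,\quad\mu'=c\mu_2,\quad F=f_1-cf_2 .
\]
Then $\mu\le\mu'\le c^2\mu$ and $\cA w=F+m$, where $m=\mu'-\mu\ge0$ is carried by $\{w=0\}$. Because of the threshold,
\[
Lu=g+\mu\quad\text{with }|g|\lesssim u,
\]
and similarly for $z$. Hence $e^{Ct}P_tu$ and $e^{Ct}P_tz$ are nondecreasing in $t$. By Jensen's inequality, for $1\le p\le4$,
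\begin{equation}\label{e:mono}
P_s\vphi^p\lesssim P_t\vphi^p\quad\text{q.e., for }0\le s\le t\text{ and }\vphi\in\{u,z,|w|\}.
\end{equation}
From $K_t\mu=e^{-t}P_tu-u+K_tf_1$ and the analogous identity for $z$, we get
\begin{equation}\label{e:flux}
K_t\mu\lesssim P_tu\ \text{ q.e.},\qquad P_tu\approx K_t\mu\approx P_tz\ \text{ $\mu$-a.e.}
\end{equation}

Our object of study is the functional
\[
\cS(\Psi)=\int\Bigl(|\nabla u|^2\divv\Psi-2\,D\Psi(\nabla u,\nabla u)-2g\,\Psi\cdot\nabla u\Bigr),\qquad\Psi\in\cV .
\]
On a smooth domain it is a boundary integral, by Rellich's identity. To estimate it we use smooth approximations.

\subsection{Smooth approximations}

Let $\Pi_n$ be the conditional expectation with respect to the first $n$ coordinates, followed by $P_{1/n}$. It commutes with $\cA$ and tends strongly to the identity in $W$, $L^2$ and $W^*$. Let $a_n\to0$ be regular values of $\Pi_nw$, and put
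\[
w_n=\Pi_nw-a_n,\qquad F_n=\Pi_nF-a_n,\qquad m_n=\Pi_nm,\qquad z_n=w_n^- .
\]
We regard these as functions on a finite-dimensional space. Then $w_n,F_n\in\cC$ are uniformly bounded, $m_n\ge0$, and $\cA w_n=F_n+m_n$. The set $U_n=\{w_n>0\}$ has a smooth boundary $\Sigma_n$. Let $\nu_n$ be its inner normal and $\sigma_n$ its surface measure weighted by the density of $\gamma$. Set
\[
\beta_n:=|\nabla w_n|\,\sigma_n+m_n\one_{\{w_n<0\}}\gamma=-\cA z_n-F_n\one_{\{w_n<0\}} .
\]
We have $z_n\to z$ in $W$, and $F=0$ on $\{w=0\}$. Therefore
\begin{equation}\label{e:beta}
\beta_n\to\mu'\quad\text{in the norm of }W^*.
\end{equation}

For a parameter $\eta\in[0,1]$, let $v_n$ minimize
\[
\cE(v,v)-2\int F_nv+\eta^2\int(1-e^{-nv})
\]
among the nonnegative $v\in W_0^{1,2}(U_n,\gamma)$, extended by zero. A minimizer exists by the direct method. Put $\chi_n=1-e^{-nv_n}$ and $g_n=F_n-\frac12\eta^2ne^{-nv_n}$.

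\begin{lemma}\label{l:approx}
The function $v_n$ is $C^1$ in $\overline{U_n}$, and $0\le v_n\le w_n^+$. Let $k_n=|\nabla v_n|$ on $\Sigma_n$. With constants independent of $n$ and $\eta$:
\begin{itemize}
\item[(a)] $\cA v_n=g_n\one_{\{v_n>0\}}-k_n\sigma_n$, and $k_n\sigma_n\le\beta_n$;
\item[(b)] $\limsup_n\|v_n-u\|_W\le\eta$, and $\eta\int|\nabla\chi_n|\lesssim1$;
\item[(c)] on $\Sigma_n$, $k_n^4t^2\lesssim(P_tv_n^2+t^2)(P_tz_n^2+t^2)$ for all $t\le1$; in particular $k_n\lesssim1$;
\item[(d)] $\limsup_n\bigl|\cS(\Psi)-\int k_n^2\,\Psi\cdot\nu_n\,d\sigma_n\bigr|\le C_\Psi\,\eta$ for each $\Psi\in\cV$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $v_n$ solves the obstacle problem in $U_n$ with obstacle $0$ and bounded right-hand side $g_n$. By the standard theory \cite{KS}, it is locally in $W^{2,p}$ up to $\Sigma_n$ for all $p<\infty$, and $\cA v_n=g_n\one_{\{v_n>0\}}$ in $U_n$. Since $\cA w_n\ge g_n$, comparison gives $v_n\le w_n$ in $U_n$. Hence $k_n\le|\nabla w_n|$, and (a) follows.

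Comparing the energies of $v_n$ and $w_n^+$, and using $\cA w_n=F_n+m_n$, we get
\[
\|v_n-w_n^+\|_W^2\le\eta^2+2\int m_nw_n^+ .
\]
The last integral tends to $\int u\,dm=0$, which proves the first part of (b). Testing (a) with $\chi_n$ and with $1$ gives
\[
\int ne^{-nv_n}|\nabla v_n|^2\lesssim1,\qquad\eta^2\int_{\{v_n>0\}}ne^{-nv_n}\lesssim1 .
\]
The second part of (b) follows by Cauchy--Schwarz.

Both $Lv_n$ and $Lz_n$ are bounded below by $-C$, so Lemma \ref{l:acf} applies to them. At $x\in\Sigma_n$ we have $M_1(s)/\sqrt s\to k_n(x)$ and $M_2(s)/\sqrt s\to|\nabla w_n(x)|\ge k_n(x)$ as $s\to0$. This gives (c).

For (d), we integrate over $U_n$ the identity
\[
\divv\bigl(|\nabla v|^2\Psi-2(\Psi\cdot\nabla v)\nabla v\bigr)=|\nabla v|^2\divv\Psi-2\,D\Psi(\nabla v,\nabla v)-2(\Psi\cdot\nabla v)Lv
\]
with $v=v_n$. All terms are integrable, so cutting off at infinity is harmless. We obtain
\begin{multline*}
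\int k_n^2\,\Psi\cdot\nu_n\,d\sigma_n=\eta^2\int\chi_n\divv\Psi\\
+\int\Bigl(|\nabla v_n|^2\divv\Psi-2\,D\Psi(\nabla v_n,\nabla v_n)-2(v_n-F_n)\Psi\cdot\nabla v_n\Bigr).
\end{multline*}
Since $(u-F)\nabla u=g\nabla u$, (d) follows from (b).
\end{proof}

\subsection{The Lipschitz bound and the field $\kappa$}

\begin{proposition}\label{p:kappa}
We have $|\nabla w|\lesssim1$ a.e. There is $\kappa\in L^\infty(\mu;H)$ such that $\cS(\Psi)=\int\kappa\cdot\Psi\,d\mu$ for every field $\Psi$ with finitely many nonzero components, all in $\cC$. For each $t\le1$, $\mu$-almost everywhere,
\begin{equation}\label{e:kappa}
|\kappa|^2\lesssim t^{-1}P_tw^2+t
\end{equation}
and
\begin{equation}\label{e:growth}
P_tw^4\lesssim t^2,\qquad K_t\mu\lesssim\sqrt t .
\end{equation}
\end{proposition}

\begin{proof}
Take $\eta=0$, so that $v_n\to u$ in $W$. The function $G(F_n\one_{\{v_n>0\}})$ is $C^1$, and its gradient is bounded by \eqref{e:bismut}. Let $h=G(F_n\one_{\{v_n>0\}})-v_n$. By Lemma \ref{l:approx}, $\cA h=0$ in $U_n$ and $|\nabla h|\le C_1$ on $\Sigma_n$, with $C_1$ independent of $n$. In $U_n$ we have $L\partial_ih=(1+\lambda_i)\partial_ih$, and so $L|\nabla h|\ge|\nabla h|$. The function $\vphi=(|\nabla h|-2C_1)^+\one_{U_n}$ vanishes near $\Sigma_n$, belongs to $L^2(\gamma)$, and satisfies $L\vphi\ge\vphi$ in the whole space. Hence $\int\zeta^2\vphi^2\le\int|\nabla\zeta|^2\vphi^2$ for every cutoff $\zeta$, which forces $\vphi=0$. Thus $|\nabla v_n|\lesssim1$, and $|\nabla u|\lesssim1$. Exchanging $u_1$ and $u_2$ gives $|\nabla z|\lesssim1$.

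By Lemma \ref{l:approx}, for $\Psi\in\cV$,
\[
|\cS(\Psi)|\lesssim\limsup_n\int|\Psi|\,(t^{-1}P_tw_n^2+t)^{1/2}\,d\beta_n=\int|\Psi|\,(t^{-1}P_tw^2+t)^{1/2}\,d\mu' .
\]
Here we used \eqref{e:beta} and the convergence of the integrands in $W$. Since $\cV$ is dense in $L^2(\mu;H)$, we obtain $\kappa$ and \eqref{e:kappa}. The formula for $\cS$ extends to the stated fields by cutting off.

Finally, (G5) applied to $w_n$ gives $P_t|w-P_tw(x)|^4(x)\lesssim t^2$ for $\mu$-a.e.\ $x$. One of the functions $u,z$ is at most $|w-P_tw(x)|$, so $\min(P_tu(x),P_tz(x))\lesssim\sqrt t$. Now \eqref{e:flux} gives \eqref{e:growth}.
\end{proof}

\section{The field $\kappa$ does not vanish}\label{s:kappa}

The goal of this section is the next statement.

\begin{theorem}\label{t:nonzero}
We have $\kappa\ne0$ $\mu$-almost everywhere.
\end{theorem}

\subsection{The frequency}

For $r>0$ consider the measure $d\mu(x)\,d\Prob(\xi)$ and the variables
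\[
y_r=e^{-r\Lambda}x+Q_r^{1/2}\xi,\qquad\zeta_r=\bigl(Q_r^{-1/2}e^{-r\Lambda}\kappa(x)\bigr)\cdot\xi .
\]
The law of $y_r$ is $(P_r\mu)\gamma$. Given $x$, the variable $\zeta_r$ is a centered Gaussian of variance at most $|\kappa(x)|^2/2r$. For a bounded weight $\psi\ge0$ which is not zero a.e., define
\begin{gather*}
q(r)=\int\psi\,P_ru^2,\qquad D(r)=\int\psi\,P_r|\nabla u|^2,\qquad N(r)=\frac{2rD(r)}{q(r)},\\
B(r)=\iint\psi(y_r)\,\zeta_r\,d\mu\,d\Prob .
\end{gather*}
The function $q$ is positive, because $P_r\psi>0$ a.e.

\begin{lemma}\label{l:freq}
We have $|(\log q)'(r)-N(r)/r|\lesssim1$, and for $0<s<t\le1$,
\[
N(s)\le N(t)+Ct^2+\int_s^t\frac{2r\,|B(r)|}{q(r)}\,dr .
\]
\end{lemma}

\begin{proof}
By bounded a.e.\ approximation we may assume that $\psi\in\cC$ and $\inf\psi>0$. Let $\psi_r=P_r\psi$ and $\theta=-\nabla\psi_r\cdot\nabla u/\psi_r$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\psi_r\gamma)$, so that $q=\|u\|^2$. Then $q'=2\langle\theta,u\rangle$. Testing $Lu=g+\mu$ with $\psi_ru$ gives $D=\langle\theta-g,u\rangle$. So $q'=2D+2\langle g,u\rangle$, which proves the first assertion, and
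\[
Dq'=2\langle\theta-\tfrac g2,u\rangle^2-\tfrac12\langle g,u\rangle^2\le2q\,\|\theta-\tfrac g2\|^2 .
\]
By \eqref{e:bismut}, $\cS(\nabla\psi_r)=B$. Using also \eqref{e:harnack},
\[
D'=B+2\int\nabla^2\psi_r(\nabla u,\nabla u)-2\langle g,\theta\rangle\ge B+2\|\theta-\tfrac g2\|^2-\tfrac12\|g\|^2-\frac Dr .
\]
Therefore
\[
N'=\frac{2r}q\Bigl(D'+\frac Dr-\frac{Dq'}q\Bigr)\ge\frac{2rB}q-Cr .\qedhere
\]
\end{proof}

\subsection{Doubling scales}

\begin{lemma}\label{l:scales}
Let $\mu(E)>0$. There is $\delta>0$ such that, for arbitrarily small $t$, some set $E_t\subset E$ with $\mu(E_t)\ge\mu(E)/4$ has the following property. For $x\in E_t$, the number $\varrho(x)=P_t|w|(x)$ satisfies
\[
\varrho(x)\ge\delta t,\qquad P_{8t}w^4(x)\lesssim\varrho(x)^4 .
\]
\end{lemma}

\begin{proof}
Let $A=\{K_t\mu\le\delta t\}$. Then
\[
\delta t\,\mu(A)\ge\int_AK_t(\one_A\mu)\,d\mu=\int_0^te^{-s}\|P_{s/2}(\one_A\mu)\|_2^2\,ds\ge e^{-1}t\,\mu(A)^2 .
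\]
So $\mu(A)\lesssim\delta$. By \eqref{e:flux} we can fix $\delta$ so that
\begin{equation}\label{e:low}
\mu(\{P_t|w|<\delta t\})\le\mu(E)/20\quad\text{for all }t\le1 .
\end{equation}

Write $n_p(t)=(P_t|w|^p(x))^{1/p}$ and $t_j=24^{-j}$. By \eqref{e:mono}, $n_4(t_j)\le C_0\,n_4(t_{j-1})$ for some $C_0\ge1$. Call $j$ \emph{good for $x$} if $n_4(t_{j-1})\le(24C_0)^3n_4(t_j)$. Suppose that $n_1(t_J)\ge\delta t_J$. Then $n_4(1)/n_4(t_J)\lesssim24^J/\delta$, so at most $J/3+C_\delta$ of the indices $j\le J$ are not good. Integrating over $x\in E$ and using \eqref{e:low}, we find infinitely many $j$ that are good on a subset of $E$ of measure at least $\mu(E)/3$.

For such $j$ let $t=3t_j$, so that $8t=t_{j-1}$. Let $E_t$ be this subset with the set in \eqref{e:low} removed. Since $|w|\lesssim P_{2t_j}|w|$, (G3), H\"older's inequality and \eqref{e:mono} give, on $E_t$,
\[
n_4(8t)\lesssim n_4(t_j)\lesssim n_2(t)\lesssim n_1(t)^{1/3}\,n_4(8t)^{2/3}.\qedhere
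\]
\end{proof}

We also need a local moment bound for $\kappa$.

\begin{lemma}\label{l:moment}
For $t\le1/4$, $\gamma$-almost everywhere,
\[
\int_0^{2t}P_r(|\kappa|^2\mu)\,dr\lesssim t^{-1}(P_{4t}w^4)^{3/4}+t\,K_{2t}\mu .
\]
\end{lemma}

\begin{proof}
Let $\Phi_r=P_{4t-r}w^2$. By \eqref{e:kappa}, $|\kappa|^2\lesssim t^{-1}\Phi_r+t$ for $0\le r\le2t$. Since $(\partial_r+L)\Phi_r=0$,
\[
\frac d{dr}P_r(\Phi_ru)=P_r\bigl(\Phi_r\mu+\Phi_rg+2\nabla\Phi_r\cdot\nabla u\bigr).
\]
Integrating,
\[
\int_0^{2t}P_r(\Phi_r\mu)\,dr\lesssim P_{2t}(\Phi_{2t}u)+\int_0^{2t}P_r\bigl(\Phi_ru+|\nabla\Phi_r||\nabla u|\bigr)\,dr .
\]
Now $P_r\Phi_r^2\le P_{4t}w^4$ and $2\int_0^{2t}P_r|\nabla\Phi_r|^2\,dr\le P_{4t}w^4$. From $Lu^2=2|\nabla u|^2+2ug$ we get $\int_0^{2t}P_r|\nabla u|^2\,dr\lesssim P_{2t}u^2$. By Cauchy--Schwarz and \eqref{e:mono}, the right-hand side above is $\lesssim(P_{4t}w^4)^{3/4}$.
\end{proof}

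\subsection{The proof of Theorem \ref{t:nonzero}}

Suppose that $E=\{\kappa=0\}$ has positive measure, and take $t$, $E_t$ and $\varrho$ from Lemma \ref{l:scales}. In this proof constants may also depend on $\mu(E)$ and $\delta$, but not on $t$. We will construct a weight $\psi$, concentrated where $z>0$, for which $B$ is negligible while $N$ increases substantially as $r$ decreases.

\smallskip
\emph{Step 1: a random point.} Choose $x$ according to the normalized measure $\mu|_{E_t}$, choose $s$ uniformly in $[t,2t]$, and run $X$ from $x$, all independently. Put $Y=X_s$ and $\varrho=\varrho(x)$. The law of $Y$ has density
\begin{equation}\label{e:lawY}
p\lesssim t^{-1}K_{2t}(\one_E\mu)\lesssim t^{-1}.
\end{equation}
For $t\le r\le8t$, \eqref{e:mono} and \eqref{e:flux} give $P_ru(x),P_rz(x)\gtrsim\varrho$ and $P_rw^4(x)\lesssim\varrho^4$. By the Paley--Zygmund inequality and (G4), there are $c_0,c_1>0$ such that
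\begin{equation}\label{e:both}
\Prob\bigl(z(Y)\ge c_0\varrho,\ u(X_{s+t})\ge c_0\varrho\bigr)\ge c_1 .
\end{equation}

Let $\hat\zeta_r=\sqrt r\,\zeta_r/|\kappa(x)|$, with $\hat\zeta_r=0$ where $\kappa=0$. Define
\[
V_1=\int_0^{2t}P_r(|\kappa|^2\mu)\,dr,\qquad V_2=\int_0^{2t}P_r(\one_{E^c}\mu)\,dr,
\]
and let $V_3$ be the density for which $\int\vphi V_3=\int_0^{2t}\iint\vphi(y_r)\,\hat\zeta_r^4\,d\mu\,d\Prob\,dr$. Note that $\int V_3\lesssim t$. Given parameters $M,\delta_1,\ve,\ve_1$, let $\mathcal G$ be the event that $z(Y)\ge c_0\varrho$ and
\begin{itemize}
\item[(i)] $P_{4t}w^4(Y)\le M\varrho^4$,
\item[(ii)] $V_3(Y)\le M\,K_{2t}\mu(Y)$,
\item[(iii)] $P_{\ve t}\one_{\{u>0\}}(Y)\le\delta_1$,
\item[(iv)] $V_2(Y)\le\ve_1K_{2t}\mu(Y)$.
\end{itemize}
We claim that each of these fails together with $z(Y)\ge c_0\varrho$ with probability at most $c_1/8$, provided that $M$ is a large constant, $\ve$ is small in terms of $\delta_1$, and $t$ is small in terms of $\ve_1$.

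For (i) this is Markov's inequality. By \eqref{e:lawY}, (ii) fails with probability $\lesssim(Mt)^{-1}\int V_3\lesssim1/M$. For (iii), the Markov property bounds the probability by
\[
\delta_1^{-1}\,\Ex\bigl[(c_0\varrho)^{-2}\,|z(X_{s+\ve t})-z(X_s)|^2\bigr].
\]
Since $P_{\ve t}z\ge e^{-C\ve t}z$, the conditional expectation of the squared difference, given $x$ and $s$, is at most
\[
P_{s+\ve t}z^2(x)-P_sz^2(x)+C\ve\,P_sz^2(x).
\]
The average of this over $s\in[t,2t]$ telescopes and is $\lesssim\ve\varrho^2$. So the probability is $\lesssim\ve/\delta_1$. Finally, for any $\vphi\in\cC$ with $0\le\vphi\le1$, (iv) fails with probability
\[
\lesssim t^{-1}\int\min\bigl(K_{2t}(\one_E\mu),V_2/\ve_1\bigr)\le t^{-1}\int\bigl((1-\vphi)K_{2t}(\one_E\mu)+\vphi V_2/\ve_1\bigr).
\]
As $t\to0$ the last expression tends to $2\int_E(1-\vphi)\,d\mu+2\ve_1^{-1}\int_{E^c}\vphi\,d\mu$, which is as small as we wish for suitable $\vphi$. This proves the claim, and we fix $M$.

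\smallskip
\emph{Step 2: the weight.} Define $\psi$ by $\int\vphi\psi=\Ex[\one_{\mathcal G}\,\varrho^{-2}\vphi(Y)]$. It is bounded, by \eqref{e:lawY} and the bound $\varrho\ge\delta t$. We have
\[
q(r)=\Ex\bigl[\one_{\mathcal G}\,\varrho^{-2}P_ru^2(Y)\bigr].
\]
By \eqref{e:both} and the claim, $q(t)\ge c_0^2c_1/2$. By (i), $q(2t)\lesssim1$. So Lemma \ref{l:freq} provides $t_1\in[t,2t]$ with
\[
N(t_1)\le N_0,\qquad q(t_1)\gtrsim1,
\]
where $N_0$ and the implicit constant do not depend on $\delta_1,\ve,\ve_1,t$. Fix $\delta_1=e^{-2N_0-2}$, and then $\ve<1$. The weight $\psi$ vanishes a.e.\ where $P_{\ve t}\one_{\{u>0\}}>\delta_1$. Hence (G1), applied at a.e.\ point and integrated against $\psi$, gives
\[
N(\ve t)\ge N_0+1 .
\]

\smallskip
\emph{Step 3: the boundary term.} Write $|\zeta_r|=r^{-1/2}|\kappa|\,\one_{E^c}\,|\hat\zeta_r|$. Conditioning on $y_r$ and applying H\"older's inequality with exponents $2,4,4$, we get
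\[
\int_0^{2t}r\,|B(r)|\,dr\le\sqrt{2t}\int\psi\,V_1^{1/2}V_2^{1/4}V_3^{1/4}.
\]
On $\mathcal G$ we have $K_{2t}\mu(Y)\lesssim\varrho$, by \eqref{e:flux}, \eqref{e:mono} and (i). Therefore $V_2(Y)\lesssim\ve_1\varrho$ and $V_3(Y)\lesssim\varrho$. By Lemma \ref{l:moment}, $V_1(Y)\lesssim\varrho^3/t+t\varrho\lesssim\varrho^3/t$. The powers of $\varrho$ and $t$ cancel, and
\begin{equation}\label{e:Bsmall}
\int_0^{2t}r\,|B(r)|\,dr\lesssim\ve_1^{1/4}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $t_2$ be the largest time in $[\ve t,t_1]$ with $N(t_2)=N_0+1$. On $[t_2,t_1]$ we have $N\le N_0+1$, and hence $q\gtrsim\ve^{N_0+1}$. Lemma \ref{l:freq} and \eqref{e:Bsmall} give
\[
1\le N(t_2)-N(t_1)\lesssim t^2+\ve^{-N_0-1}\ve_1^{1/4}.
\]
This is false if we take $\ve_1$ small and then $t$ small. \qed

\section{The proof of Theorem \ref{t:main}}\label{s:proof}

By Lemma \ref{l:reduce} it remains to prove Theorem \ref{t:balanced}. This is the content of Propositions \ref{p:bv}, \ref{p:graphs} and \ref{p:ac}.

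\subsection{A function of bounded variation}

The total variation of a bounded function $\chi$ is
\[
T(\chi)=\sup\Bigl\{\int\chi\divv\Psi:\ \Psi\in\cV,\ |\Psi|\le1\Bigr\}.
\]

\begin{proposition}\label{p:bv}
Up to a $\mu$-null set, $\X$ is a countable union of Borel sets $E$ with the following property. There are $c_0,t_0>0$ and a Borel function $\chi:\X\to[0,1]$, with $T(\chi)<\infty$ and $\chi=0$ on $\{w<0\}$, such that for each $t\le t_0$,
\begin{equation}\label{e:dens}
P_t\chi\ge c_0\quad\text{and}\quad P_t\one_{\{w<0\}}\ge c_0\qquad\mu\text{-a.e.\ on }E .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eta>0$ in Lemma \ref{l:approx}, and let $B_n=\{x\in\Sigma_n:k_n(x)\ge\eta\}$. Along a subsequence, $\chi_n\to\chi$ weakly in $L^2$ and $\one_{B_n}\beta_n\to\vartheta_\eta\mu$ weakly in $W^*$, where $0\le\vartheta_\eta\le c^2$ by \eqref{e:beta}. We have $T(\chi)\lesssim1/\eta$. Since $\chi_n=0$ on $\{w_n\le0\}$, we may take $\chi=0$ on $\{w<0\}$.

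We have $k_n^2\sigma_n\le\eta\beta_n+C\one_{B_n}\beta_n$. So Lemma \ref{l:approx}(d) gives
\[
\Bigl|\int\kappa\cdot\Psi\,d\mu\Bigr|\le C_\Psi\eta+C\int|\Psi|\,\vartheta_\eta\,d\mu,\qquad\Psi\in\cV .
\]
If $\vartheta$ is a weak limit point of $(\vartheta_{1/j})_j$ in $L^2(\mu)$, it follows that $|\kappa|\lesssim\vartheta$. By Theorem \ref{t:nonzero}, $\vartheta>0$ $\mu$-a.e. Hence the sets $E=\{\vartheta_{1/j}\ge1/l\}$, $j,l\ge1$, cover $\mu$-almost all of $\X$.

Fix one of them, with $\eta=1/j$. Note that $v_n^2\le\chi_n(w_n^+)^2+n^{-2}$. By Lemma \ref{l:approx}(c), for $0\le\vphi\in\cC$,
\[
\eta^4t^2\int_{B_n}\vphi\,d\beta_n\lesssim\int\vphi\,\bigl(P_t(\chi_n(w_n^+)^2)+n^{-2}+t^2\bigr)\bigl(P_tz_n^2+t^2\bigr)\,d\beta_n .
\]
Both factors in the last integrand are bounded in $W\cap L^\infty$. The first converges weakly in $L^2$ and the second strongly. So the integrand converges weakly in $W$, and \eqref{e:beta} allows us to pass to the limit. We get
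\[
\eta^4t^2\,\vartheta_\eta\lesssim\bigl(P_t(\chi u^2)+t^2\bigr)\bigl(P_tz^2+t^2\bigr)\quad\mu\text{-a.e.}
\]
By \eqref{e:growth} each factor is $\lesssim t$. Therefore, on $E$ and for small $t$, both $P_t(\chi u^2)$ and $P_tz^2$ are at least $c(j,l)\,t$. Cauchy--Schwarz and \eqref{e:growth} now give \eqref{e:dens}.
\end{proof}

\subsection{The Lipschitz graphs}

The cone condition will come from an elementary Gaussian lemma.

\begin{lemma}\label{l:cone}
For each $c_0\in(0,1)$ there are $R,\delta>0$ with the following property. Let $e$ be a unit vector with finitely many nonzero coordinates, let $Z$ be a Borel set, and let $\vphi\in\cC$, $0\le\vphi\le1$, satisfy
\[
\Ex\,\vphi(\xi)\ge c_0/2,\qquad\Ex\dist(\nabla\vphi(\xi),\R_+e)\le\delta,\qquad\Ex\,(\vphi\one_Z)(\xi)\le\delta .
\]
Then $\Prob(\xi+h\in Z)<c_0$ for every $h\in H$ with $|h|\le R$ and $h\cdot e\ge R/5$.
\end{lemma}

\begin{proof}
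Let $\bar\vphi(s)=\Ex[\vphi(\xi)\mid\xi\cdot e=s]$. By (G5) in the directions orthogonal to $e$, $\Ex|\vphi(\xi)-\bar\vphi(\xi\cdot e)|\lesssim\delta$. Also $\Ex\,(\bar\vphi')^-(\xi\cdot e)\le\delta$. Choose $R_0$ with $\Prob(|\xi\cdot e|>R_0)\le c_0/4$, and let $R=10R_0$. Then $\bar\vphi\ge c_0/4$ at some point of $[-R_0,R_0]$. So, if $\delta$ is small, $\bar\vphi\ge c_0/8$ on $[R_0,2R]$. With $Z'=Z\cap\{R_0\le x\cdot e\le2R\}$, it follows that $\Prob(\xi\in Z')\lesssim\delta/c_0$. By the Cameron--Martin formula and Cauchy--Schwarz,
\[
\Prob(\xi+h\in Z)\le c_0/4+\Prob(\xi+h\in Z')\le c_0/4+e^{R^2/2}\,\Prob(\xi\in Z')^{1/2}.
\]
This is less than $c_0$ if $\delta$ is small.
\end{proof}

\begin{proposition}\label{p:graphs}
Each set $E$ from Proposition \ref{p:bv} is covered, up to a $\mu$-null set, by countably many Lipschitz graphs.
\end{proposition}

\begin{proof}
Discarding a null set, we may assume that at each point of $E$, \eqref{e:dens} holds for a.e.\ $t\le t_0$ and $K_t\mu\lesssim\sqrt t$ for all rational $t\le1$. Let $T=T(\chi)$ and $\tilde\chi_j=\Pi_j\chi\in\cC$. The formula $\nabla P_t=e^{-t\Lambda}P_t\nabla$ and duality give $\int|\nabla\tilde\chi_j|\le T$. Moreover,
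\[
\int K_1|\tilde\chi_j-\chi|\,d\mu=\int|\tilde\chi_j-\chi|\,K_1\mu\to0 .
\]
Passing to a subsequence and discarding another null set, we may assume that $K_1|\tilde\chi_j-\chi|\to0$ on $E$.

Let $\ve>0$ be small. Choose $\Psi\in\cV$ with $|\Psi|\le1$ and $-\int\chi\divv\Psi\ge T-\ve$. For large $j$ the function
\[
\alpha_j=(1+\ve)|\nabla\tilde\chi_j|-\Psi\cdot\nabla\tilde\chi_j\ge0
\]
has integral at most $(2+T)\ve$. Apply Lemma \ref{l:balayage} to $\alpha_j\gamma$ and $\sqrt\ve\,\mu$. We obtain sets $S_j\subset E$ with $\mu(E\setminus S_j)\le(2+T)\sqrt\ve$ on which
\begin{equation}\label{e:max}
K_t\alpha_j\lesssim\sqrt{\ve t}\quad\text{for all rational }t\le1 .
\end{equation}
The set $S=\limsup_jS_j$ also satisfies $\mu(E\setminus S)\le(2+T)\sqrt\ve$. So it is enough to cover $S$ for each small $\ve$.

By composing $\Psi$ with cutoff functions, we find finitely many $\phi\in\cC$, $0\le\phi\le1$, such that the sets $\{\phi=1\}$ cover $\X$ and $|\Psi-e'|\le\ve$ on $\{\phi>0\}$. Here $e'=e'(\phi)$ is a vector with finitely many nonzero coordinates and $0<|e'|\le1$. Put $e=e'/|e'|$. For any vector $v$ we have $|v|-e\cdot v\le2(|v|-e'\cdot v)$. Hence $\vphi_j=\phi\tilde\chi_j$ satisfies
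\begin{equation}\label{e:phij}
|\nabla\vphi_j|-\partial_e\vphi_j\le2\alpha_j+4\|\nabla\phi\|_\infty .
\end{equation}
Split $S$ into countably many Borel sets $S'$, on each of which $\phi$ is fixed and $P_t\phi\ge1-c_0/4$ for all $t$ below a fixed positive number. We claim that there is $r_0>0$ such that
\begin{equation}\label{e:claim}
x,\,x+h\in S',\quad h\in H,\quad|h|\le r_0\qquad\Longrightarrow\qquad h\cdot e\le|h|/2 .
\end{equation}

Suppose that $h\cdot e>|h|/2$. Let $R$ be as in Lemma \ref{l:cone} and $r=|h|^2/R^2$. Choose $j$ with $x\in S_j$ and $K_1|\tilde\chi_j-\chi|(x)\le\ve r$. By \eqref{e:max}, \eqref{e:phij} and Markov's inequality, if $r_0$ is small there is $t\in[r,2r]$ for which \eqref{e:dens} holds at both $x$ and $x+h$, and
\[
P_t(|\nabla\vphi_j|-\partial_e\vphi_j)(x)\lesssim\sqrt{\ve/t},\qquad P_t|\tilde\chi_j-\chi|(x)\lesssim\ve .
\]
Since $e$ has finitely many nonzero coordinates, as $t\to0$ we have
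\[
Q_t^{1/2}e=\sqrt{2t}\,(e+o(1)),\qquad\sqrt{2t}\,Q_t^{-1/2}e^{-t\Lambda}e=e+o(1).
\]
Gaussian integration by parts gives $|P_t\partial_e\vphi_j(x)|\lesssim t^{-1/2}$, and so $P_t|\nabla\vphi_j|(x)\lesssim t^{-1/2}$. From the identity $\bigl|v-|v|e\bigr|^2=2|v|(|v|-e\cdot v)$ and Cauchy--Schwarz,
\[
P_t\bigl|\nabla\vphi_j-|\nabla\vphi_j|e\bigr|(x)\lesssim\ve^{1/4}t^{-1/2}.
\]

Now let $J(\xi)=e^{-t\Lambda}x+Q_t^{1/2}\xi$, $\vphi=\vphi_j\circ J$ and $Z=J^{-1}\{w<0\}$. The estimates above and \eqref{e:Q} show that $\Ex\dist(\nabla\vphi(\xi),\R_+e)\lesssim\ve^{1/4}$ if $r_0$ is small. Also $\Ex\,\vphi(\xi)\ge\frac34c_0-C\ve$ and $\Ex\,(\vphi\one_Z)(\xi)\lesssim\ve$. The vector $\tilde h=Q_t^{-1/2}e^{-t\Lambda}h$ satisfies $|\tilde h|\le R$ by \eqref{e:Q}, and $\tilde h\cdot e\ge R/5$ if $r_0$ is small. So, for $\ve$ small in terms of $c_0$, Lemma \ref{l:cone} gives
\[
P_t\one_{\{w<0\}}(x+h)=\Prob(\xi+\tilde h\in Z)<c_0 .
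\]
This contradicts \eqref{e:dens} and proves \eqref{e:claim}.

Finally, split $S'$ into pieces on which $x\cdot e$ varies by at most $r_0/2$. On each piece \eqref{e:graph} holds: for $|x-y|\le r_0$ by \eqref{e:claim}, and for $|x-y|>r_0$ trivially. By inner regularity, $\mu$-almost all of each piece is a countable union of compact sets.
\end{proof}

\subsection{Absolute continuity}

\begin{proposition}\label{p:ac}
For every Lipschitz graph $\Gamma$ we have $\mu|_\Gamma\ll\sigma_\Gamma$.
\end{proposition}

\begin{proof}
It is enough to show that $\mu(B)=0$ when $B\subset\Gamma$ is compact and $\gamma(B+\R e)=0$. Let $\pi_n$ be the projection on the first $n$ coordinates. By compactness, the closed cylinders $\pi_n^{-1}\pi_n(B+\R e)$ decrease to $B+\R e$. So for $\ve>0$ there is $\vphi\in\cC$, constant in the direction $e$, with $0\le\vphi\le1$, $\vphi=1$ on $B$ and $\int\vphi\le\ve$.

Let $d_n(x)=\dist(\pi_nx,\pi_nB)$ and $\psi=\vphi\,(1-d_n/\delta)^+$, where $0<\delta<1$. Since $|\nabla u|\lesssim1$,
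\[
\mu(B)\le\int\psi\,d\mu=\int f_1\psi-\cE(u,\psi)\lesssim\int_{\{d_n\le\delta\}}\bigl(|\nabla\vphi|+\vphi/\delta\bigr).
\]
As $n\to\infty$, the sets $\{d_n\le\delta\}$ decrease to $B+\{h\in H:|h|\le\delta\}$. By \eqref{e:graph}, this set meets each line parallel to $e$ in a set of diameter at most $6\delta$. The conditional measures of $\gamma$ on these lines have densities bounded by a constant $C_e$. Hence $\mu(B)\lesssim C_e(\delta\|\nabla\vphi\|_\infty+\ve)$. Let $\delta\to0$ and then $\ve\to0$.
\end{proof}

Theorem \ref{t:balanced}, and with it Theorem \ref{t:main}, is now proved.

\section{Proof of Corollary \ref{c:spde}}

The sine coefficients embed $C_0[0,1]$ in $\X$ as a Borel subset, so $\Omega^\pm$ are disjoint Borel sets. For $b=0$ the solution of \eqref{e:spde} is the process $X$ with $\lambda_i=\pi^2i^2$. Its paths are continuous in $C_0[0,1]$, and by the Feldman--H\'ajek theorem $P_t(x,\cdot)\ll\gamma$ for all $x\in L^2(0,1)$ and $t>0$; see \cite{DZ}.

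Let $\omega_{\Omega^+}(B)=0$. By the Markov property at time $t$,
\[
\Prob_{x^+}(t<\tau<\infty,\ X_\tau\in B)\le\int\Prob_y(0<\tau<\infty,\ X_\tau\in B)\,P_t(x^+,dy)=0 .
\]
Since $\tau>0$ almost surely, letting $t\to0$ shows that $\omega^+\ll\omega_{\Omega^+}$ when $b=0$.

For general $b$, stop the solution at a fixed time or when its supremum norm reaches $R$, whichever comes first. Up to that time the drift $b(U)$ is bounded in $L^2(0,1)$. By Girsanov's theorem \cite{DZ}, the law of the stopped solution is then equivalent to the one for $b=0$. Letting the fixed time and $R$ tend to infinity, we again get $\omega^+\ll\omega_{\Omega^+}$. The same holds for $\omega^-$.

Hence $\omega^+\wedge\omega^-\ll\omega_{\Omega^+}\wedge\omega_{\Omega^-}$, and Theorem \ref{t:main} applies. The measures $\omega^\pm$ are carried by $C_0[0,1]\subset H$, so the graphs can be taken inside $H$. By \eqref{e:graph}, each of them lies in the graph of a Lipschitz function on a closed hyperplane of $L^2(0,1)$. \qed

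\medskip
The same argument with $\X=\R^{n+1}$, and with Brownian motion in place of $U$, deduces Theorem A from Theorem \ref{t:main}.

\end{document}
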